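\documentclass{amsart}
\usepackage{amsmath,amssymb}

\title[Infinitely generated Kleinian groups]{An ending lamination theorem for infinitely generated Kleinian groups of bounded genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbf{C}}
\def\H{\mathbf{H}}
\def\W{\mathbf{W}}
\def\T{\mathcal{T}}
\def\s{\mathcal{S}}
\def\B{\mathcal{B}}
\def\G{\Gamma}
\def\sl{\mathfrak{sl}_2\C}
\def\diam{\mathrm{diam}\,}

\keywords{Kleinian group, infinitely generated group, ending lamination, rigidity}
\begin{document}

\begin{abstract}
Consider a hyperbolic 3-manifold $N$, whose fundamental group need not be finitely generated, exhausted by compact submanifolds whose boundary components are incompressible and have bounded genus. We prove that $N$ is determined by its topological type and the invariants of its tame ends. Cusps are allowed if the cutting surfaces have no accidental parabolic elements. Thus the wild ends, of which there may be uncountably many, carry no moduli. In particular, Mostow rigidity holds for $N$ if it has neither cusps nor tame ends. Nothing is assumed about the number of cutting surfaces, the topology between them, essential annuli, or injectivity radii.
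\end{abstract}
\maketitle

\section{Introduction}
The classification of finitely generated Kleinian groups has two halves, both resting on the tameness of ends (\cite{Bo}, \cite{Ag}, \cite{CG}). The first says that all admissible end invariants are realised. Ohshika obtained such results by constructing limits of quasi-conformal deformations in \cite{OhL} and \cite{OhC}, and this half was completed by Ohshika \cite{OhD} and Namazi-Souto \cite{NS}. The second half is the ending lamination theorem of Brock, Canary and Minsky (\cite{Mi2}, \cite{BCM}), which says that the topological type and the end invariants determine the group.

For an infinitely generated group, an end of the quotient manifold need not be a product. Such a wild end has neither a conformal structure nor an ending lamination, and one has to ask whether it can carry moduli of some other kind.

Hyperbolic structures on manifolds with wild ends were constructed by Souto-Stover \cite{SS}. Cremaschi \cite{Cr} determined which of the manifolds having an exhaustion with incompressible boundary components of bounded genus are hyperbolic. Uniqueness has been known in situations where a uniform bi-Lipschitz model is available: for gluings of finitely many kinds of pieces with bounded combinatorics, by Brock-Minsky-Namazi-Souto \cite{BMNS}, and for geometric limits of surface groups, by Ohshika-Soma \cite{OS}. The rigidity theorems of Sullivan \cite{Su} and McMullen \cite{Mc3} apply to infinitely generated groups, but they start from a quasi-conformal conjugacy. The difficulty is that a homeomorphism between manifolds of infinite type has no evident reason to be homotopic to a quasi-isometry.

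In this paper we shall prove uniqueness assuming only a bound on the genus of the cutting surfaces. For a hyperbolic 3-manifold $N=\H^3/\G$, let $N^0$ denote the complement of standard neighbourhoods of the cusps. An end of $N^0$ is {\em tame} if it has a neighbourhood homeomorphic to $F\times[0,\infty)$ for a compact surface $F$. Let $\G_1$ be a finitely generated subgroup of $\G$. We call an end of $(\H^3/\G_1)^0$ {\em transient} if it is geometrically finite and the corresponding components of the domain of discontinuity of $\G_1$ meet the limit set of $\G$.

\begin{dfn}\label{bounded genus}
A torsion-free non-abelian Kleinian group $\G$ has {\em bounded genus} if there are a number $m$ and finitely generated subgroups $\G_1\subset\G_2\subset\cdots$ with union $\G$ such that, for every $j$,
\begin{enumerate}
\item all the ends of $(\H^3/\G_j)^0$ are incompressible, and
\item the surface facing each transient end has $|\chi|\le m$ and has no accidental parabolic elements.
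\end{enumerate}
\end{dfn}

The basic example is a manifold $N$ without cusps which is an increasing union of compact connected submanifolds $M_j$, each of whose boundary components is incompressible in $N$ and has genus at most $g$. One takes $\G_j=\pi_1(M_j)$. The number of components of $\partial M_j$ may grow arbitrarily fast.

A tame end of a manifold of bounded genus lifts to an end of $(\H^3/\G_j)^0$ for large $j$. Hence it has an end invariant, which is a marked conformal structure or an ending lamination. Our main theorem is the following.

\begin{thm}\label{main}
Let $\G$ be a Kleinian group of bounded genus, and $N=\H^3/\G$. Let $N'$ be any hyperbolic 3-manifold, and $f:N\to N'$ an orientation-preserving homeomorphism taking $N^0$ onto $N'^0$. If $f$ preserves the end invariant of every tame end, then $f$ is homotopic to an isometry.
\end{thm}

\begin{cor}\label{Mostow}
Let $N$ be a hyperbolic 3-manifold of bounded genus having neither cusps nor tame ends. Then every homeomorphism from $N$ to a complete hyperbolic 3-manifold is homotopic to an isometry.
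\end{cor}

The key step is a uniform boundedness theorem for finitely generated groups, Theorem \ref{bounded}. Take a geometrically finite group, and vary the conformal structures on any number of boundary components with $|\chi|\le m$, in an arbitrary way. The theorem says that a surface subgroup with $|\chi|\le m$ which has no curves in common with these components moves only by a distance depending on $m$.

\begin{rem}
\begin{enumerate}
\item Theorem \ref{bounded} also applies to skinning maps. A bound on the diameter of the skinning map of an acylindrical manifold, in terms of the topology of the entire boundary, was conjectured by Minsky; see Kent \cite{Ke}, Kent-Minsky \cite{KM} and Bromberg-Kent-Minsky \cite{BKM}. Such a bound would not suffice for Theorem \ref{main}. We need a bound which is independent of the number of boundary components and which allows essential annuli. Independence of the number of components was obtained for acylindrical reflection groups by Luo-Zhang \cite{LZ}, by a different method.
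\item We use the ending lamination theorem for finitely generated groups, and do not reprove it. We make no claim about cutting surfaces which are compressible or have unbounded genus.
\end{enumerate}
\end{rem}

The proof goes as follows. We join two conformal structures by a chain of noded structures which follows a geodesic in the curve graph of each component, all components moving at the same time. We argue by induction on complexity, in the manner of Masur-Minsky \cite{MM}. (Deformations passing through noded structures were also used by Bridgeman-Brock-Bromberg \cite{BBB}.) The $k$-th link of the chain is separated from the subgroup under consideration by a product region of depth about $k$, as we shall see in \S3. In \S4 we show that its effect is exponentially small in $k$. This belongs to the inflexibility theory of McMullen \cite{Mc3} and Brock-Bromberg \cite{BB}. The new points are a weight of critical growth, which makes the estimate independent of the number of components, and a change of gauge, which prevents cusps from serving as short cuts. In \S5 we sum the estimates. In \S6 we combine the resulting bound with a contraction property going back to McMullen (\cite{Mc1}, \cite{Mc2}), and apply them along the exhaustion.

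\section{Preliminaries}
Kleinian groups are torsion-free and non-abelian. We fix the number $m$. The letters $C$ and $c$ denote positive constants, varying from line to line, which depend only on $m$ and on parameters indicated in parentheses.

We say that a point is {\em $L$-non-elementary} for a Kleinian or Fuchsian group if two non-commuting elements move it by at most $L$. We shall use the following consequences of the Margulis lemma. The elements moving a given point by at most $L$ lie in at most $C(L)$ maximal abelian subgroups. They lie in a single one if the injectivity radius at the point is less than $c(L)$. On a hyperbolic surface of finite area with $|\chi|\le m$, a point with injectivity radius at least $\epsilon$ is $C(\epsilon)$-non-elementary.

Let $V$ be a compact oriented surface with $\chi(V)<0$. A {\em curve} in $V$ is an isotopy class of non-peripheral essential simple closed curves. We denote by $\xi(V)$ the number of curves in a pants decomposition, and by $d_V$ the distance in the curve graph, which is the Farey graph if $\xi(V)=1$. The Teichm\"uller space $\T(V)$ carries the Teichm\"uller metric, and products of such spaces carry the supremum metric. We identify the Teichm\"uller spaces for the two orientations of $V$ by complex conjugation.

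A {\em surface group} is a Kleinian group identified with $\pi_1(V)$ so that the peripheral elements are parabolic. Other parabolic elements are called accidental. If the group is geometrically finite, its conformal boundary consists of a {\em top} $V\setminus C^+$ and a {\em bottom} $V\setminus C^-$. Here $C^\pm$ are multicurves with no common component, which together represent the accidental parabolic elements. Accordingly, we call each component of the complement of the convex hull in $\H^3$ a top end or a bottom end.

Let $(M,P)$ be a pared manifold whose free boundary $S=\partial M\setminus P$ is non-empty and incompressible. The geometrically finite structures on $(M,P)$ are parametrised by their conformal boundaries, which range over $\T(S)$; see \cite{Mo} and \cite{CM}. By Bers' inequality, the length of a curve of $S$ in the 3-manifold is at most twice its length in the conformal boundary. We shall need the following results.

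\begin{thm}\label{known}
Let $G$ be a finitely generated Kleinian group with incompressible ends and relative compact core $(M,P)$.
\begin{enumerate}
\item {\rm(\cite{BCM})} The group $G$ is determined up to conjugacy by the marked homeomorphism type of $(M,P)$ and the end invariants.
\item {\rm(\cite{OhL}, \cite{BCM}, \cite{OhD})} The group $G$ is an algebraic limit of geometrically finite structures on $(M,P)$ which have the same conformal structures as $G$ on the components facing its geometrically finite ends.
\item {\rm(\cite{Th}, \cite{Ca})} If $G$ lies in a Kleinian group $\G$ of infinite covolume, then each degenerate end for $G$ has a neighbourhood finitely covering a neighbourhood of a tame degenerate end for $\G$. In particular, if $\G$ is geometrically finite, then so is $G$.
\end{enumerate}
\end{thm}

A {\em noded structure} $Y$ on $S$ consists of a multicurve, whose components are called nodes, and a marked conformal structure of finite type on its complement. Let $P_Y$ be the union of $P$ and annular neighbourhoods of the nodes. The pair $(M,P_Y)$ need not be pared. We cut $M$ along a maximal family of disjoint, non-parallel essential annuli with boundaries in $P_Y$, and discard the components with abelian fundamental groups. The remaining components are pared manifolds, with paring loci made of the cutting annuli and parts of $P_Y$. We call them the {\em pieces} of $Y$. Their free boundaries together form the complement of the nodes. We give each piece the geometrically finite structure with conformal boundary prescribed by $Y$.

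Let $Y_0$ be a noded structure, and $\W$ a family of components of the complement of its nodes, each with $|\chi|\le m$ and $\xi\geq1$. The {\em slice} $\s$ determined by these data is the set of noded structures obtained from $Y_0$ by putting arbitrary noded structures on the members of $\W$. We call these members the {\em moving components}. Let $B$ be the union of $P_{Y_0}$ and the moving components, slightly shrunk so as to be disjoint. We say that an element of $\pi_1(M)$ {\em adheres to} a lift of a component of $B$ to the universal cover of $M$ if it commutes with a non-trivial element of the stabiliser of this lift. A non-peripheral element stabilising a lift of $W\in\W$ is {\em cylindrical} if it adheres to another lift of a component of $B$.

By the characteristic pair theorem for $(M,B)$ (\cite{JS}, \cite{Jo}), the cylindrical elements of $W$ are carried by the subsurface $\Sigma_W$ in which the characteristic pair meets $W$. One of the following holds.
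\begin{itemize}
\item $W$ is {\em acylindrical}: it has no cylindrical elements.
\item $W$ is {\em framed}: $\Sigma_W$ has a non-peripheral boundary curve. We choose one such curve $\phi_W$ and call it the frame. It bounds an embedded essential annulus in $(M,B)$, and has intersection number zero with every cylindrical element.
\item $W$ is a {\em lid}: $\Sigma_W=W$. Then $W$ is a component of the horizontal boundary of an $I$-bundle whose entire horizontal boundary lies in the moving components.
\end{itemize}

\begin{dfn}\label{observer}
An {\em observer} for $\s$ is an oriented surface $V$ with $|\chi(V)|\le m$, together with a subgroup $H\cong\pi_1(V)$ of $\pi_1(M)$, of one of the following two types.
\begin{enumerate}
\item[(I)] The peripheral elements of $H$ are conjugate into $P$, and no non-peripheral element of $H$ adheres to a lift of a component of $B$.
\item[(II)] $V$ is a subsurface of $S$ bounded by nodes of $Y_0$ and curves of $\partial P$, and $H$ is the stabiliser of a lift $\tilde V$. A non-peripheral element of $H$ adheres to no lift of $V$ or of a component of $B$, except those contained in $\tilde V$.
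\end{enumerate}
\end{dfn}

Every acylindrical moving component is an observer of type (II). An observer for $\s$ is also an observer for every slice contained in $\s$. In type (II), the centraliser of a non-peripheral element of $H$ lies in $H$.

\begin{lem}
For every $Y\in\s$, the group $H$ lies in the group of a piece of $Y$, up to conjugacy, and is a geometrically finite surface group with connected bottom.
\end{lem}
\begin{proof}
In type (I), consider the action of $H$ on the tree dual to the cutting annuli. Peripheral elements fix vertices. If $H$ fixed no vertex, some curve of $V$ would fix an edge, and hence would adhere to a lift of a component of $B$. Therefore $H$ lies in a piece. It is geometrically finite by Theorem \ref{known} and has no accidental parabolic elements, so it is quasi-Fuchsian.

In type (II), no cutting annulus ends in the interior of $V$, so $V$ lies in one piece. The restriction of $Y$ to $V$ is the top of $H$. The only accidental parabolic elements of $H$ are the nodes in $V$, and these belong to the top.
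\end{proof}

We denote the bottom by $\sigma_V(Y)\in\T(V)$, and its invariant domain by $\Delta$. Let $\mu$ be a Beltrami differential on $Y$. We lift it to the domain of discontinuity of the piece containing $H$, and extend it by zero. Then $d\sigma_V(\mu)$ is represented by $\mu|\Delta$. In particular $\|d\sigma_V(\mu)\|\le\|\mu\|_\infty$.

Call a curve {\em short} on $Y$ if it is a node or the core of an embedded annulus of modulus $m_0$. We choose $m_0>0$, depending only on $m$, so that every noded structure on a moving component has a short curve, and any two adjacent curves are short on some common structure. Given disjoint annuli of modulus $m_0$, we obtain a {\em pinching path} $Y_t$ $(t\geq0)$ by lengthening each of them to modulus $m_0e^t$. It ends at a structure $Y_\infty$ in which the cores have become nodes. Its velocity is represented by a Beltr ami differential of norm $3/2$ supported on the middle thirds of the annuli, where the injectivity radius is at most $Ce^{-t}$. The following is proved in the appendix.

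\begin{prop}\label{continuity}
If $Y_t$ is a pinching path in $\s$ and $\sigma_V(Y_t)$ converges in $\T(V)$, then its limit is $\sigma_V(Y_\infty)$.
\end{prop}

\section{Some results on surface subgroups}
We shall use two known theorems about surface groups of type $W$ with $|\chi(W)|\le m$. Fix $L_0$, depending only on $m$, large enough for the first of them, and larger than twice the hyperbolic length of any short curve.

\begin{thm}[Minsky {\cite[Theorem 3.1]{Mi1}}]\label{quasiconvex}
The curves whose lengths in the 3-manifold are at most $L_0$ form a $C$-quasi-convex subset of the curve graph of $W$.
\end{thm}

The next one is the filling theorem of Thurston \cite[\S9.5]{Th} and Canary \cite{Ca}; for the general case with cusps, see also the Lipschitz model theorem of \cite{Mi2}.

\begin{thm}\label{filling}
Let $x$ be a point of the convex core with injectivity radius at least $\epsilon$. Then there is a $1$-Lipschitz map, in the given homotopy class, from a hyperbolic structure of finite area on $W$, whose image passes within $C(\epsilon)$ of $x$. Consequently $x$ is $C(\epsilon)$-non-elementary.
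\end{thm}

Now let $Y\in\s$, and let $W$ be a moving component in which no node of $Y$ is cylindrical. Then $W$ lies in a single piece. Let $G$ be the group of this piece, and $N=\H^3/G$. The following is a local form of Thurston's theorem on window frames \cite{Th3}.

\begin{lem}\label{frame}
If $W$ is framed, it contains a curve $\alpha$ of length at most $L_0$ in $N$ with $d_W(\alpha,\phi_W)\le C$.
\end{lem}
\begin{proof}
We may assume that $\phi=\phi_W$ is loxodromic. The annulus issuing from $\phi$ then ends on a curve $\phi'$ in a moving component. This curve is homotopic into our piece but not into a cutting annulus. So it lies in a connected part $W'$ of that component which belongs to our piece. Let $G_1,G_2\subset G$ be the groups of lifts of $W$ and $W'$ joined by a lift of the annulus. Every non-peripheral element of $G_1$ lying in $G_2$ is cylindrical.

Take pleated surfaces $X_1,X_2$ for $G_1,G_2$ realising $\phi,\phi'$. Their universal covers both contain the axis of $\phi$. Let $\alpha$ be a shortest simple closed geodesic on $X_1$. We may assume that it crosses $\phi$. Let $x_1,x_2,\dots$ be the successive points at which the axis enters a lift of the standard collar of $\alpha$. They are at least $c$ apart along the axis. They are $C$-non-elementary, so the injectivity radius at these points is at least $c$ in $N$, and hence also on $X_2$.

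Fix $\delta>0$ much smaller than these constants. The thick parts of the unit tangent bundles of $X_1$ and $X_2$ are covered by boundedly many balls of diameter $\delta$. Hence there are $i<j\le C$ such that the tangent vectors of the axis at $x_i$ and $x_j$ are $\delta$-close over both $X_1$ and $X_2$. We obtain $a_1\in G_1$ and $a_2\in G_2$ taking $x_i$ to within $\delta$ of $x_j$. By the bound on the injectivity radius, $a_1=a_2$. This element almost translates along a geodesic of $X_1$, so it is non-peripheral, and therefore cylindrical. Thus $i(a_1,\phi)=0$ and $i(a_1,\alpha)\le C$. A non-peripheral boundary curve of the subsurface filled by $a_1$ is disjoint from $\phi$ and crosses $\alpha$ boundedly many times. This bounds $d_W(\alpha,\phi)$.
\end{proof}

We say that $W$ has {\em depth at least $r$} at $Y$ if it is framed or acylindrical, has no cylindrical nodes, and contains two curves of length at most $L_0$ in $N$ whose distance in the curve graph is at least $r$.

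Fix a Margulis constant so small that the components of the thin part are at least $1$ apart. In upper half-space coordinates $(z,t)$, with $y=\mathrm{Im}\,z$, each rank-one cusp is the quotient of $\{t\geq t_0\}$ by $z\mapsto z+1$, for a universal $t_0$. We define a path pseudo-metric on $N$ which is the hyperbolic metric on the thick part, vanishes on Margulis tubes and rank-two cusps, and is $|dy|/t_0$ on rank-one cusps. Let $E_W$ be the union of the components of the complement of the convex core which face $W$. Let $e_W$ be the pseudo-distance from $E_W$. We regard functions on $N$ also as functions on $\H^3$.

\begin{lem}\label{depth}
Suppose that $W$ has depth at least $r$. Let $x\in\H^3$ lie within $L$ of the complement of the rank-one cusps, and suppose that $e_W(x)\le c(L)r-C(L)$. Then there is a lift of $W$ whose stabiliser $G_W\subset G$ has the following properties.
\begin{enumerate}
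\item The closed ball $B(x,L)$ is disjoint from the bottom ends of $G_W$.
\item Every element of $G$ moving $x$ by at most $L$ lies in $G_W$.
\end{enumerate}
If moreover $e_W(x)>0$, then $x$ lies in the convex hull of $G_W$.
\end{lem}
\begin{proof}
Take a path in $N$ from $E_W$ to the image of $x$ with pseudo-length at most $\ell=e_W(x)+1$. We may assume that it makes at most $C\ell$ passages through the thin part. Replace each passage through a rank-one cusp by a path along its boundary. Replace each passage through a tube by a path going radially to the core, along the core, and radially out. In rank-two cusps we similarly go very deep. Let $p$ be the resulting path, and $K$ its union with the image of $B(x,L)$. For each $L'$, the loops of length at most $L'$ meeting $K$ represent elements of at most $C(L,L')\ell$ conjugacy classes of maximal abelian subgroups.

Let $D$ be a large constant. By Theorem \ref{quasiconvex} there are at least $r/(2D)-1$ curves $\alpha_i$ in $W$, of length at most $L_0$ in $N$, at mutual distances at least $D$. The parabolic curves form at most two simplices, and the cylindrical curves are disjoint from the frame. After discarding boundedly many $\alpha_i$, we may assume that all of them are loxodromic and at distance at least $D/3$ from every cylindrical curve. Let $X_i$ be a pleated surface in the class of $W$ realising $\alpha_i$.

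Suppose that $X_i$ meets $K$. The point of intersection lies at bounded depth in the cusps of $X_i$, because $K$ does so in the rank-one cusps of $N$. Hence it lies on a loop of length at most $C(L)$ representing a curve $\beta_i$, and $d_W(\alpha_i,\beta_i)\le C(L)$. If $D$ is large in terms of $L$, the $\beta_i$ are distinct and not cylindrical. So no two of them have commuting conjugates in $G$. It follows that at most $C(L)\ell$ of the $X_i$ meet $K$. Under our hypothesis, some $X_i$ is disjoint from $K$.

Lift $p$ to a path $\tilde p$ ending at $x$. It starts in the end over a component $\Omega'$ of the domain of discontinuity of $G$, and this is a top end for a lift of $W$. Let $G_W$ be the stabiliser of this lift. The corresponding lift of $X_i$ lies in the convex hull of $G_W$, and separates the top ends from the bottom ends. It is disjoint from $\tilde p\cup B(x,L)$, which gives (1).

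If $g$ moves $x$ by at most $L$, it is also disjoint from $g\tilde p$. So the end over $g\Omega'$, which lies outside the convex hull of $G_W$, is a top end of $G_W$. Then $g\Omega'=g'\Omega'$ for some $g'\in G_W$, since distinct components of the top of $G_W$ are distinct in the conformal boundary of $G$. The stabiliser of $\Omega'$ lies in $G_W$, and we get (2). The last assertion follows from (1), because $e_W$ vanishes on the top ends.
\end{proof}

\section{Inflexibility theorem}
This section is devoted to the following theorem. Its constants do not depend on the number of moving components.

\begin{thm}\label{inflexible}
Let $V$ be an observer for $\s$, and $Y\in\s$. Let $\mu$ be a Beltrami differential on $Y$, supported on the moving components, with $\|\mu\|_\infty\le1$.
\begin{enumerate}
\item If $\mu$ is supported where the injectivity radius of $Y$ is at most $\iota$, then $\|d\sigma_V(\mu)\|\le C\iota^{1/4}$.
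\item If $\mu$ is supported on components of depth at least $r$, then $\|d\sigma_V(\mu)\|\le Ce^{-cr}$.
\item In all cases $\|d\sigma_V(\mu)\|\le k_0$, where $k_0<1$ depends only on $m$.
\end{enumerate}
\end{thm}

We may assume that $\xi(V)\geq1$. By dominated convergence, it is enough to prove (1) and (2) when $\mu$ has compact support. Let $G\supset H$ be the group of the piece containing $H$, and $N=\H^3/G$. Only the part of $\mu$ on this piece matters.

We regard $\sl$ as the space of holomorphic vector fields on the sphere. Each $x\in\H^3$ determines a Hermitian norm on it, so we get a flat bundle $E$ over $N$ with a metric. Let $v$ be a continuous vector field on the sphere with $\bar\partial v=\mu$, and put $u(g)=v-g_*v\in\sl$ for $g\in G$. By a {\em potential} we mean an $\sl$-valued function $s$ on an invariant open subset of $\H^3$ such that
$$s(gx)=g_*s(x)+u(g).$$
Its differential is a closed $E$-valued $1$-form on the quotient.

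Let $s_0(x)$ be the orthogonal projection of $v$ to $\sl$, in $L^2$ of the visual metric at $x$. This is a potential. Put $\omega=ds_0$, and let $\nu_x$ be the visual probability measure at $x$.

\begin{lem}\label{Poisson}
We have $d^*\omega=0$ and $|\omega(x)|\le C\int|\mu|\,d\nu_x$. The form $\omega$ is square integrable outside any neighbourhood of the support of $\mu$ in the Kleinian manifold.
\end{lem}
\begin{proof}
The map $v\mapsto d^*ds_0(x)$ is complex linear, and equivariant under the stabiliser of $x$. The representation $\sl$ occurs only once in the space of vector fields, so this map is a multiple of $v\mapsto s_0(x)$. It vanishes on $\sl$, hence identically. The map $v\mapsto\omega(x)$ has a smooth kernel and vanishes on the kernel of $\bar\partial$. So it is obtained by integrating $\bar\partial v$ against a smooth kernel, which gives the inequality.

Outside a neighbourhood of the support, the inequality gives $|\omega|=O(e^{-2d})$, where $d$ is the distance from the convex core. The $d$-neighbourhood of the convex core has volume $O(e^{2d})$, since $G$ is geometrically finite.
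\end{proof}

Next we derive a weighted form of the inequality of Matsushima-Murakami \cite{MaMu}. Let $e_1,e_2,e_3$ be an orthonormal frame. Let $J_i$ be the adjoint action on $E$ of the infinitesimal translation with velocity $e_i$. The $J_i$ are Hermitian, and are the standard spin-one matrices. The flat connection is $\nabla+\sum e^i\otimes J_i$, where $\nabla$ is the canonical metric connection. Therefore $d+d^*=D+T$, where
$$D=\sum_i(e^i\wedge-\iota_{e_i})\nabla_{e_i},\qquad T=\sum_i(e^i\wedge+\iota_{e_i})\otimes J_i.$$
The endomorphism $T$ is Hermitian and parallel, and it anticommutes with each $e^i\wedge-\iota_{e_i}$. Hence $DT=-TD$.

The operators $e^i\wedge+\iota_{e_i}$ act as $\pm$ the Pauli matrices $\tau_i$ on each irreducible summand. So $T$ is a sum of copies of $\pm\sum\tau_i\otimes J_i$. The eigenvalues of $\sum\tau_i\otimes J_i$ are $1$ and $-2$. Thus $|\beta|\le|T\beta|\le2|\beta|$ for every form $\beta$.

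Let $\varphi\geq0$ be a Lipschitz function with compact support. Integration by parts and $DT=-TD$ give
$$2\,|\mathrm{Re}\,(D\beta,\varphi T\beta)|\le\int|d\varphi|\,|\beta|\,|T\beta|.$$
Consequently, for every $\beta$ which is locally in $H^1$,
\begin{equation}\label{weighted}
\int\Bigl(\varphi-\frac{|d\varphi|}2\Bigr)|T\beta|^2\le\int\varphi\,|(d+d^*)\beta|\,|T\beta|.
\end{equation}

The critical rate of growth for $\varphi$ in (\ref{weighted}) is $2$, and we shall use a weight growing at most at this rate. For $o\in\H^3$, let $n(o)$ be the number of elements of $G$ moving $o$ by at most $1$, and put
$$F(x)=\Bigl(\sum_{g\in G}\cosh^{-4}d(go,x)\Bigr)^{1/2},\qquad\kappa=1-\frac{|d\log F|}2,\qquad\|\beta\|_o^2=\int_NF\kappa\,|\beta|^2.$$
A ball of radius $R$ contains at most $Cn(o)e^{2R}$ points of the orbit of $o$. So $F$ is a smooth function on $N$, satisfies $F^2\le Cn(o)$, and tends to $0$ at infinity. Writing $d_g=d(go,\cdot)$ and $w_g=F^{-2}\cosh^{-4}d_g$, we have $\sum w_g=1$ and
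\begin{equation}\label{deficit}
\kappa=1-\Bigl|\sum_gw_g\tanh(d_g)\,\nabla d_g\Bigr|>0.
\end{equation}

\begin{lem}\label{weight}
\begin{enumerate}
\item If $\beta$ is closed and coclosed on $B(o,1/2)$, then $|\beta(o)|^2\le C\,n(o)^{1/2}\|\beta\|_o^2$.
\item At an $L$-non-elementary point, $\kappa\geq c(L)$.
\end{enumerate}
\end{lem}
\begin{proof}
On $B(o,1/2)$ the function $F^2$ is comparable to $n(o)$, and a definite proportion of the weights $w_g$ belongs to points at bounded distance. So $\kappa\geq c$ there. The ball covers its image in $N$ at most $n(o)$ times. Now (1) follows from the interior elliptic estimate.

Suppose that (2) fails for a sequence of examples, and normalise the point to be the centre of the ball model. By (\ref{deficit}), a subsequence of the measures $\sum w_g\delta_{go}$ converges to the Dirac mass at a point $\zeta$ of the sphere. If $a$ moves the centre by at most $L$, then $w_{ag}\geq e^{-4L}w_g$. Hence the limits of the two non-commuting elements both fix $\zeta$. This contradicts J{\o}rgensen's theorem \cite{Jor} that an algebraic limit of non-elementary discrete groups is non-elementary and discrete.
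\end{proof}

We call $o\in\H^3$ an {\em $L$-observation point} if the following two conditions hold.
\begin{enumerate}
\item[(a)] Some non-peripheral element $h\in H$ moves $o$ by at most $L$.
\item[(b)] There is a round disc in $\Delta$, disjoint from its other $H$-translates, such that the open half-space over it meets $B(o,L)$.
\end{enumerate}

\begin{lem}\label{points}
Let $o$ be an $L$-observation point.
\begin{enumerate}
\item Either $n(o)\le C(L)$, or the elements moving $o$ by at most $1$ lie in a cyclic loxodromic group whose non-trivial elements adhere to no lift of a component of $B$. In particular, $o$ lies at bounded depth in the cusps.
\item If $\Omega'$ is a component of the domain of discontinuity of $G$ lying over a moving component, then $o$ lies within $L$ of the convex hull of the complement of $\Omega'$.
\item If $W$ lies in our piece and has depth at least $r$, then $e_W(o)\geq c(L)r-C(L)$.
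\end{enumerate}
\end{lem}
\begin{proof}
By (b) and comparison of visual areas, at most $C(L)$ elements of $H$ move $o$ by at most $1$. If $n(o)$ is large, all the elements of $G$ moving $o$ by at most $1$ commute with $h$. In type (II) they would lie in $H$. So $V$ is of type (I), and (1) follows.

If (2) fails, then $B(o,L)$ lies in the end over $\Omega'$, so $h$ stabilises $\Omega'$. Then $V$ is of type (II), and this end is a top end of $H$. This contradicts (b).

If (3) fails, Lemma \ref{depth} gives a lift $\tilde W$ with $h\in G_W$. Then $V$ is of type (II) and $\tilde W\subset\tilde V$. So $\Delta$ lies over the bottom of $G_W$, and (b) contradicts part (1) of Lemma \ref{depth}.
\end{proof}

\begin{lem}\label{boundary}
Let $o$ be an $L$-observation point, and $0<\iota\le1$. Suppose that $\iota=1$, or that the injectivity radius of $Y$ is at most $\iota$ on the support of $\mu$. Then $\|\omega\|_o^2\le C(L)\bigl(\iota/n(o)\bigr)^{1/2}$.
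\end{lem}
\begin{proof}
Applying (\ref{weighted}) with $\varphi=\max(F-\epsilon,0)$, we get
$$\int_{F>\epsilon}F\kappa\,|\omega|^2\le4\epsilon\int_{F>\epsilon}|\omega|^2.$$
Let $p_g(z)$ be the density of $\nu_{go}$. For $go=(z_g,t_g)$, it is $t_g^2/\pi(|z-z_g|^2+t_g^2)^2$. Put $p=(\sum p_g^2)^{1/2}$. Then $p\,dx\,dy$ descends to a measure $\nu$ on the conformal boundary. The distance formula in the upper half-space gives $F(z,t)\le4\pi t^2p(z)$. So over any coordinate patch $A$ in the domain of discontinuity, $\epsilon$ times the volume of $\{F>\epsilon\}$ is at most $2\pi\nu(A)$. Letting $\epsilon\to0$ and using Lemma \ref{Poisson}, we obtain
$$\|\omega\|_o^2\le C\,\nu(\mathrm{supp}\,\mu).$$
The measure with density $\sum p_g$ has total mass at most $1$ on the conformal boundary, and $p^2\le(\max p_g)\sum p_g$. Hence it suffices to show that $p_g\le C(L)\,(\iota/n(o))\sum_{g'}p_{g'}$ on the support of $\mu$, for every $g$.

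Let $z$ be a point of the support, lying in a component $\Omega'$ with Poincar\'e metric $\rho$. Take a coordinate in which $\infty\in\partial\Omega'$. By Lemma \ref{points}(2), every point $z'\in\Omega'$ satisfies
$$(|z'-z_g|^2+t_g^2)^{1/2}\geq c(L)\,\mathrm{dist}(z',\partial\Omega').$$
By the Koebe distortion theorem, $\log(p_g/\rho^2)$ is then $C(L)$-Lipschitz for the Poincar\'e metric. There are at least $1/\iota$ elements $a$ of the stabiliser of $\Omega'$ moving $z$ by at most $2$ in this metric. There are $n(o)$ elements $b$ moving $o$ by at most $1$. For all of these, $p_{agb}(z)\geq c(L)p_g(z)$. If $n(o)$ is bounded, we use only $b=1$. Otherwise the products $agb$ are all distinct, by Lemma \ref{points}(1). In both cases the required inequality follows.
\end{proof}

We record two facts about a parabolic element $\gamma(z)=z+1$ of $G$. First, since the deformation keeps $\gamma$ parabolic, we can subtract an element of $\sl$ from $v$ and from all potentials so that $u(\gamma)=0$. Secondly, expanding $q\in\sl$ in powers of $z-z_0$, we see that
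\begin{equation}\label{cusp}
|q-q(z_0)\partial_z|\le C\,|\gamma_*q-q|
\end{equation}
in the norm at $(z_0,t)$, whenever $t$ is bounded above and below.

\begin{lem}\label{Teichmuller}
There is $L_1$, depending only on $m$, with the following property. If a potential $s$ is defined near all $L_1$-observation points and satisfies $|ds|\le b$ at these points, then $\|d\sigma_V(\mu)\|\le Cb$.
\end{lem}
\begin{proof}
Let $Z=\Delta/H$. Let $\hat\rho$ be its Poincar\'e metric divided by the minimum of $1$ and the injectivity radius. Let $Z^0$ be the complement of standard cusp neighbourhoods. Each point of $Z^0$ lies on a non-peripheral loop of bounded $\hat\rho$-length, and is the centre of an embedded $\hat\rho$-ball of definite radius.

In a coordinate with $\infty\notin\Delta$, put $o(z)=(z,1/\hat\rho(z))$. By the Koebe distortion theorem, this map is coarsely Lipschitz for $\hat\rho$ and is $H$-equivariant up to bounded error. Moreover $o(z)$ is a $C$-observation point when $z$ lies over $Z^0$.

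Cover $Z^0$, with bounded multiplicity, by $\hat\rho$-balls of a small definite radius, and add one neighbourhood of each cusp. Take a subordinate partition of unity with bounded gradients, and lift it to functions $\chi_i$ on $\Delta$. For the lifted balls, choose equivariantly points $o_i$ within bounded distance of the images of their centres, and put $q_i=s(o_i)$. If two balls meet, the segment joining $o_i$ to $o_j$ consists of $L_1$-observation points, for a suitable $L_1$. So $|q_i-q_j|\le Cb$ in the norm at $o_i$.

Now consider a lifted cusp neighbourhood with generator $\gamma(z)=z+1$, normalised so that $u(\gamma)=0$. For an adjacent ball, the height of $o_j$ is bounded above and below, and $|\gamma_*q_j-q_j|\le Cb$. By (\ref{cusp}) there is a multiple $q_i$ of $\partial_z$ within $Cb$ of $q_j$. It is $\gamma$-invariant, so it is within $Cb$ of the fields of all adjacent balls. We make these choices equivariantly.

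The vector field $w=\sum\chi_iq_i$ on $\Delta$ satisfies $w-g_*w=u(g)$ for $g\in H$, and $|\bar\partial w|\le Cb$. Thus $v-w$ descends to $Z$. In the coordinate $z$ at a cusp it grows at most polynomially, whereas an integrable holomorphic quadratic differential $\phi$ decays exponentially. By Stokes' theorem, $\int_Z\phi\mu=\int_Z\phi\,\bar\partial w$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inflexible}(1)]
By Lemmata \ref{weight} and \ref{boundary}, $|\omega|\le C\iota^{1/4}$ at every $L_1$-observation point. We apply Lemma \ref{Teichmuller} to $s_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inflexible}(2)]
Let $e$ be the minimum of the functions $e_W$ over the components $W$ of depth at least $r$ which carry $\mu$. It is constant on tubes and rank-two cusps, and depends only on $y$ in rank-one cusps. By Lemma \ref{depth} and Theorem \ref{filling}, every point of the thick part with $0<e\le cr-C$ is $C$-non-elementary. By Lemma \ref{points}(3), after adjusting the constants, $e>cr-C$ at all $(L_1+1)$-observation points.

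Let $R$ be a large constant, and $U_i=\{e>iR\}$. As long as $(i+1)R\le cr-C$, we shall construct $1$-forms $\beta_i$ on $N$, starting with $\beta_0=\omega$, with the following properties. On $U_i$, the form $\beta_i$ is coclosed, square integrable, and the differential of a potential $s_i$. Moreover
\begin{equation}\label{halving}
\|\beta_{i+1}\|_o\le\tfrac12\|\beta_i\|_o\quad\text{for every }o\in\H^3.
\end{equation}
Granting this, Lemmata \ref{weight} and \ref{boundary} give $|\beta_i|\le C2^{-i}$ at all $L_1$-observation points. Lemma \ref{Teichmuller}, applied to the last $s_i$, then finishes the proof.

Suppose that $\beta_i$ is given. We first change the gauge in each rank-one cusp. Normalise its generator $\gamma$ as above, so that $u(\gamma)=0$. For $y$ with $e(y)>iR$, let $b(y)$ be the maximum of $|\beta_i|$ on the annulus in the cusp defined by this value of $y$ and $t_0\le t\le2t_0$. Let $q_y$ be the value of $s_i$ at the point $(\sqrt{-1}\,y,t_0)$, and put $\zeta(y)=q_y(\sqrt{-1}\,y)$. Integrating $\beta_i$ around the cusp gives $|\gamma_*q_y-q_y|\le Cb(y)$. By (\ref{cusp}), on the annulus we have
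$$|s_i-\zeta(y)\partial_z|\le Cb(y),\qquad|\zeta'(y)|\le Cb(y).$$
Take a smooth function $\chi(t)$ which is $0$ near $t_0$ and $1$ for $t\geq2t_0$. In the cusp, replace $s_i$ by $(1-\chi)s_i+\chi\,\zeta(y)\partial_z$. Doing this in all rank-one cusps gives a new potential on $U_i$. Let $\hat\beta$ be its differential.

We have $|\hat\beta|\le Cb(y)$ for $t_0\le t\le2t_0$, and
$$\hat\beta=\zeta'(y)\,dy\otimes\partial_z\quad\text{for }t\geq2t_0.$$
The pointwise norm of this last form is comparable to $|\zeta'(y)|$. Where $e\geq iR+R/2$, the elliptic estimate bounds $b(y)$ by the $L^2$-norm of $\beta_i$ on the unit neighbourhood of the annulus. In particular, $\hat\beta$ is square integrable on $\{e\geq iR+R/2\}$.

Let $f$ be the function of $e$ which is $0$ for $e\le iR+R/2$, is $1$ for $e\geq(i+1)R$, and is linear in between. Put
$$\eta=d(f\hat\beta)=df\wedge\hat\beta.$$
This form vanishes on tubes and rank-two cusps, where $df=0$. It also vanishes for $t\geq2t_0$ in rank-one cusps, since both factors are multiples of $dy$ there. On the rest of $N$ we have $|df|\le C/R$. So the unit neighbourhood of the support of $\eta$, and those of the annuli meeting it, consist of $C$-non-elementary points. There $\kappa\geq c$ by Lemma \ref{weight}. Since $|d\log F|\le2$, we obtain
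\begin{equation}\label{source}
\int_NF\kappa^{-1}|\eta|^2\le\frac C{R^2}\|\beta_i\|_o^2.
\end{equation}

By (\ref{weighted}), compactly supported sections $s$ of $E$ satisfy $\|s\|_{L^2}\le\|ds\|_{L^2}$. So $d$ has closed range, and we can write $f\hat\beta=ds+\beta_{i+1}$, where $s$ is a section of $E$ and $\beta_{i+1}$ is square integrable and coclosed. Then $d\beta_{i+1}=\eta$. On $U_{i+1}$ we have $f=1$, so $\beta_{i+1}$ is the differential of a potential there.

Finally, apply (\ref{weighted}) to $\beta_{i+1}$, with $\varphi$ equal to $F$ times cut-off functions whose gradients tend uniformly to $0$. With the Cauchy-Schwarz inequality this gives
$$\|\beta_{i+1}\|_o^2\le\int_NF\kappa^{-1}|\eta|^2.$$
By (\ref{source}), we get (\ref{halving}) if $R$ is large enough in terms of $m$.
\end{proof}

The proof of the last part follows the amenability argument of McMullen \cite{Mc1}; compare also Barrett-Diller \cite{BD}.

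\begin{proof}[Proof of Theorem \ref{inflexible}(3)]
Let $\phi$ be a holomorphic quadratic differential on $\Delta/H$ with $\int|\phi|=1$. Let $X=\Omega'/G'$ be a component of the conformal boundary of $G$ lying in a moving component. Let $I$ be the set of cosets $Hg$ such that $g\Omega'\subset\Delta$, and put $\phi_i=g^*\phi$ on $\Omega'$ for $i=Hg$. The group $G'$ acts on $I$. A non-peripheral element of $H$ cannot stabilise $g\Omega'\subset\Delta$, by Definition \ref{observer}. Hence this action has cyclic or trivial stabilisers.

Put $\psi_X=\sum\phi_i$ and $a_X=\int_X\sum|\phi_i|$. Then
$$\sum_Xa_X\le1,\qquad\int_{\Delta/H}\phi\mu=\sum_X\int_X\psi_X\mu.$$
By part (1), we can fix $\iota$ so that the total mass of the $|\psi_X|$ on the $\iota$-thin parts is at most $1/8$. Call $X$ good if the mass of $|\psi_X|$ on its $\iota$-thick part is at least $a_X/4$.

We claim that $\int_X|\psi_X|\le(1-\delta)a_X$ for good $X$, where $\delta>0$ depends only on $m$. Suppose that there is a sequence of counterexamples with $\delta\to0$. Rescale so that $a_X=1$. Uniformise $\Omega'$ by the unit disc, taking the origin to a thick point where the hyperbolic norm of $\psi_X$ is at least $c$. After passing to a subsequence, $\psi_X$ converges to a non-zero differential $\psi$. We may also assume that two non-commuting elements $a,b\in G'$, of bounded displacement at the origin, converge. The elements $a,b$ generate a free group.

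Choose $z$ and a connected open set $U$ containing $z$ and the limits of $az$ and $bz$, whose closure is compact and avoids the zeros of $\psi$. The functions $f_i=\phi_i/\psi_X$ are holomorphic on $U$ and have sum $1$. The integrals $\int_U\sum|f_i|$ are bounded, and $\int_U\sum(|f_i|-\mathrm{Re}f_i)\to0$. Since $|\mathrm{Im}f|^2\le2|f|(|f|-\mathrm{Re}f)$, we get $\int_U\sum|\mathrm{Im}f_i|\to0$. Hence $\sum|f_i'|\to0$ locally uniformly on $U$.

So the vectors $(|f_i(z)|)\in\ell^1(I)$, whose norms are at least $1$, are asymptotically invariant under $a$ and $b$. They yield an invariant mean for the action of the free group of rank two on the disjoint union of the sets $I$. This action has amenable stabilisers, so the free group would be amenable. This contradiction proves the claim.

Let $A$ be the sum of the $a_X$ over the components which are not good. If $A\le1/2$, then $\sum\int|\psi_X|\le1-\delta/2$. Otherwise $\sum\int|\psi_X|\le(1-A)+A/4+1/8\le3/4$.
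\end{proof}

\section{Boundedness theorem}
We can now prove the theorem on which Theorem \ref{main} rests.

\begin{thm}\label{bounded}
There are constants $D_0$ and $k_0<1$, depending only on $m$, with the following property. For every pared manifold with incompressible free boundary, every slice $\s$ and every observer $V$ for $\s$, the set $\sigma_V(\s)$ has diameter at most $D_0$. On the subset $\T(\W)=\prod_{W\in\W}\T(W)$ of $\s$, the map $\sigma_V$ is $k_0$-Lipschitz.
\end{thm}

The second assertion follows by integrating Theorem \ref{inflexible}(3). For the first one, let $\lambda(\s,V)\le1$ be the supremum of $\|d\sigma_V(\mu)\|$, taken over all $Y\in\s$ and all $\mu$ supported on the moving components with $\|\mu\|_\infty\le1$. We shall prove the following statement by induction on $\xi$.
\begin{quote}
$(*_\xi)$ There are $C_\xi,\theta_\xi>0$, depending only on $m$ and $\xi$, such that $\diam\sigma_V(\s)\le C_\xi\lambda(\s,V)^{\theta_\xi}$ whenever all the moving components have complexity at most $\xi$.
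\end{quote}
For $\xi=0$ the slice is a point. Assume $(*_{\xi-1})$, and let $\s$ be as in $(*_\xi)$.

Take $Y\in\s$, a subfamily $\W'\subset\W$, and a curve $\gamma_W$ in each $W\in\W'$. The {\em block} $\B$ determined by these data is the set of elements of $\s$ which agree with $Y$ outside $\W'$ and on which every $\gamma_W$ is short. We call the members of $\W'$ active. We define $\lambda(\B,V)$ as above, using the points of $\B$ and differentials supported on the active components.

\begin{lem}\label{block}
There is $\theta>0$, depending only on $m$, such that $\diam\sigma_V(\B)\le C\lambda(\B,V)^\theta$ for every block $\B$ and every observer $V$ for $\s$.
\end{lem}
\begin{proof}
Starting from any point of $\B$, pinch simultaneously all the $\gamma_W$ which are not yet nodes. The pinching path stays in $\B$. By Theorem \ref{inflexible}(1), its image under $\sigma_V$ has length at most
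$$C\int_0^\infty\min\bigl(\lambda(\B,V),e^{-t/4}\bigr)\,dt\le C\lambda(\B,V)^{1/2}.$$
By Proposition \ref{continuity}, this image converges to the image of the endpoint. The endpoints lie in the subset of $\B$ where all the $\gamma_W$ are nodes. This is a slice whose moving components have complexity at most $\xi-1$, and $(*_{\xi-1})$ applies to it.
\end{proof}

Given $Y\in\s$, a subfamily $\W'$, and a curve $\phi_W$ in each $W\in\W'$, we construct a {\em chain} of blocks. In each $W\in\W'$, take a geodesic $\gamma^W_0=\phi_W,\gamma_1^W,\dots,\gamma^W_{n_W}$ in the curve graph, ending at a curve which is short on $Y$. Let $\B_k$ be the block determined by $Y$, the components with $n_W\geq k$, and the curves $\gamma_k^W$. Consecutive blocks intersect, and the last one contains $Y$. The block $\B_0$ depends only on the $\phi_W$ and the restriction of $Y$ to the complement of $\W'$.

Suppose that, at every point of $\B_k$, all the active components have depth at least $k-C$. Then Theorem \ref{inflexible}(2) and Lemma \ref{block} give
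\begin{equation}\label{link}
\diam\sigma_V(\B_k)\le C\min\bigl(\lambda(\s,V),e^{-ck}\bigr)^\theta.
\end{equation}
If this holds for all $k$ beyond a constant, then together with Lemma \ref{block} it gives
\begin{equation}\label{sum}
\sum_k\diam\sigma_V(\B_k)\le C\lambda(\s,V)^{\theta/2}.
\end{equation}
We treat the three kinds of moving components in turn.

\begin{lem}\label{framed}
If $Y,Y'\in\s$ differ only on framed components, then the distance between $\sigma_V(Y)$ and $\sigma_V(Y')$ is at most $C\lambda(\s,V)^{\theta/2}$.
\end{lem}
\begin{proof}
Let $\W'$ consist of the framed components, and let the $\phi_W$ be their frames. Take the chains for $Y$ and $Y'$. They have the same block $\B_0$. Let $k\geq3$. At a point of $\B_k$, each node in an active component $W$ is disjoint from $\gamma_k^W$. So it crosses the frame, and is not cylindrical. By Lemma \ref{frame} and Bers' inequality, $W$ has depth at least $k-C$. Hence (\ref{sum}) applies to both chains.
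\end{proof}

\begin{lem}\label{lids}
Suppose that $Y,Y'\in\s$ differ only on lids, and that the non-peripheral boundary curves of $\Sigma_W$ are nodes for all framed $W$. Then $\sigma_V(Y)=\sigma_V(Y')$.
\end{lem}
\begin{proof}
Let $W$ be a lid. Every vertical boundary annulus of its $I$-bundle has both boundary curves among the nodes and the paring curves. So the $I$-bundle is separated from the rest of $M$ by the cutting annuli, and the structure on $W$ affects only pieces contained in it.

The group $H$ does not lie in such a piece. Indeed, a subgroup of index at most two in $H$ would then stabilise a lift $\tilde W$ of $W$. So $V$ would be of type (II), with $\tilde W\subset\tilde V$. By Definition \ref{observer}, $W$ would be acylindrical, which it is not.
\end{proof}

\begin{lem}\label{acylindrical}
If $Y,Y'\in\s$ differ only on acylindrical components, then the distance between $\sigma_V(Y)$ and $\sigma_V(Y')$ is at most $C\lambda(\s,V)^{\theta/2}$.
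\end{lem}
\begin{proof}
Let $\W'$ be the family of acylindrical components. Let $\s'\subset\s$ be the slice through $Y$ in which only these move. Each $W\in\W'$ is an observer for $\s$. So we have a map
$$\sigma=(\sigma_W)_{W\in\W'}:\s'\to\T(\W').$$
Its restriction to $\T(\W')\subset\s'$ is $k_0$-Lipschitz, and hence has a unique fixed point $X$. We first show that $\sigma(\s')$ lies within a distance $C$ of $X$.

Take any $Y_1\in\s'$, and put $Z=\sigma(Y_1)$. Let $\phi_W$ be a short curve on the component $Z_W$ of $Z$, and form the chain for $Y_1$ and these curves. Put $\delta_k=\diam\sigma(\B_k)$. By Lemma \ref{block}, there is $C_1$, depending only on $m$, such that $\delta_k\le C_1$ for all $k$.

Suppose that $\sum_{l>k}\delta_l\le1$ for some $k$. Then $\sigma(\B_k)$ lies within $1+C_1$ of $Z$. So at each point of $\B_k$, a short curve on the bottom of an active component $W$ is within bounded distance of $\phi_W$ in the curve graph. This curve and $\gamma_k^W$ both have length at most $L_0$ in the 3-manifold. Thus $W$ has depth at least $k-C$. By (\ref{link}), applied to the observers in $\W'$, we get $\delta_k\le C_2e^{-c_2k}$, with $C_2$ and $c_2$ depending only on $m$.

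Choose $k_1$ so that $\sum_{k\geq k_1}C_2e^{-c_2k}\le1$. Downward induction, starting from the last block, shows that $\sum_{k\geq k_1}\delta_k\le1$. Therefore $\sum_k\delta_k\le1+k_1C_1$.

Now $Z$, regarded as a point of $\s'$, lies in $\B_0$. Hence $d(\sigma(Z),Z)\le1+k_1C_1$. Since $\sigma$ is a contraction on $\T(\W')$, we conclude that
$$d(Z,X)\le\frac{1+k_1C_1}{1-k_0},$$
as was claimed.

Finally, let $\phi_W$ be a short curve on $X_W$, and form the chains for $Y$ and $Y'$ with these curves. By what we have just proved, the active components have depth at least $k-C$ throughout $\B_k$. So (\ref{sum}) applies to both chains, which have the same block $\B_0$.
\end{proof}

Let $Y,Y'\in\s$ be arbitrary. Using Lemma \ref{framed}, we replace them by structures which agree on the framed components and have the nodes required in Lemma \ref{lids}. By Lemma \ref{lids}, we may then make them agree on the lids. Lemma \ref{acylindrical} bounds the remaining distance. This proves $(*_\xi)$, and completes the proof of Theorem \ref{bounded}.

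\section{Proof of the main theorem}
Let $\G=\bigcup\G_j$ be as in Definition \ref{bounded genus}. We may assume that every $\G_j$ is non-abelian. If $N$ has finite volume, Theorem \ref{main} is the Mostow-Prasad rigidity theorem, so we assume that the volume is infinite. We call a component of the domain of discontinuity of $\G_j$ transient if it lies over a transient end.

\begin{lem}\label{separation}
Fix $j$. For all sufficiently large $k$, no loxodromic element of $\G_j$ commutes with a non-trivial element of the stabiliser in $\G_k$ of a transient component for $\G_k$.
\end{lem}
\begin{proof}
Suppose that, for infinitely many $k$, there is a transient component $\Omega_k$ whose stabiliser $G_k\subset\G_k$ shares an axis with $\G_j$. The group $G_k$ is a surface group without accidental parabolic elements. Its convex hull contains this axis, which lies in the convex hull $\mathcal H$ of $\G_j$. It also contains the boundary component of the convex hull of $\G_k$ facing $\Omega_k$, which is disjoint from the interior of $\mathcal H$. The convex hull of $G_k$ remains connected when its own cusp neighbourhoods are removed. Hence it contains a point $x_k\in\partial\mathcal H$ outside these neighbourhoods.

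Either $x_k$ lies in a Margulis tube of $G_k$, or Theorem \ref{filling} applies to it. In both cases a loxodromic element of $G_k$ moves $x_k$ by a bounded distance. So $x_k$ lies at bounded depth in the cusps of $\G_j$. The surface $\partial\mathcal H/\G_j$ has finite area. After translating by elements of $\G_j$, we may therefore assume that the $x_k$ stay in a compact subset of $\H^3$.

By Theorem \ref{filling}, there are hyperbolic surfaces $X_k$ and $G_k$-equivariant $1$-Lipschitz maps from their universal covers to $\H^3$, whose images meet a fixed compact set. We claim that the non-cuspidal parts of the $X_k$ have bounded diameters. There are boundedly many thick components, each of bounded diameter. A thin collar maps into a Margulis tube of $N$, since $G_k$ has no accidental parabolic elements. Only finitely many tubes meet any given compact subset of $N$. So a collar which comes within a given distance of the base point has a core curve of length bounded below, and hence has bounded diameter. The claim follows by crossing the collars one at a time.

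Consequently $G_k$ is generated by elements of $\G$ which move a fixed point of $\H^3$ by a bounded distance. So there are only finitely many possibilities for $G_k$. Each has at most two invariant components. Hence one and the same domain is a component of the domain of discontinuity of $\G_k$, and is transient, for infinitely many $k$. But the limit set of $\G$ is the closure of the union of the limit sets of the $\G_k$, so it is disjoint from this domain. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Passing to a subsequence, we may assume that Lemma \ref{separation} holds with $k=j+1$ for every $j$. Let $\vartheta:\G\to\G'=\pi_1(N')$ be the isomorphism induced by $f$. Put $N_j=\H^3/\G_j$ and $N_j'=\H^3/\vartheta(\G_j)$. The map $f$ lifts to a homeomorphism $N_j\to N'_j$ preserving cusps. We use it to identify their relative compact cores with one pared manifold $(M_j,P_j)$. Let $\W_j$ be the family of free boundary components facing the transient ends of $N_j^0$. We call the other free boundary components permanent.

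An end of $N_j^0$ is non-transient exactly when it has a neighbourhood finitely covering a neighbourhood of a tame end of $N^0$. For degenerate ends this is Theorem \ref{known}(3). For geometrically finite ends, both conditions say that the corresponding domain is a component of the domain of discontinuity of $\G$. The same characterisation holds for $N'$, and it is topological. Therefore $N_j$ and $N_j'$ have the same end invariants on the permanent components, and both are geometrically finite on $\W_j$.

Fix $k$. By Theorem \ref{known}(2), the inclusion of $\G_k$ is an algebraic limit of geometrically finite structures $\rho_n$ on $(M_k,P_k)$ which have the conformal structures of $N_k$ on its geometrically finite ends. Let $\rho_n'$ be obtained from $\rho_n$ by replacing the conformal structures on $\W_k$ with those of $N'_k$. These are quasi-conformal deformations of the $\rho_n$ with bounded dilatation. So a subsequence of $\rho_n'$ converges to a quasi-conformal deformation of $\G_k$. The limit has the same parabolic locus and ending laminations as $N_k$, hence as $N_k'$. By Lemma \ref{univalent} below, it has the same conformal boundary as $N'_k$. By Theorem \ref{known}(1), it is $\vartheta|\G_k$.

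The manifolds defined by $\rho_n$ and $\rho_n'$ are homeomorphic to $N_k$, with cusps and markings preserved. Hence, for $j\le k$, the restrictions $\rho_n|\G_j$ and $\rho_n'|\G_j$ are geometrically finite structures on $(M_j,P_j)$. The permanent components of $M_j$ finitely cover permanent components of $M_k$, so the two conformal structures agree on them. Let $d_j$ be the distance in $\T(\W_j)$ between the remaining conformal structures.

For $j<k$, the structures $\rho_n|\G_{j+1}$ and $\rho_n'|\G_{j+1}$ lie in one slice for $(M_{j+1},P_{j+1})$, whose moving components are the members of $\W_{j+1}$ other than pairs of pants. Let $V\in\W_j$. The non-peripheral elements of $\pi_1(V)$ are loxodromic, by Definition \ref{bounded genus}. By Lemma \ref{separation}, $V$ is therefore an observer of type (I) for this slice. With the appropriate orientation of $V$, the point $\sigma_V$ is the conformal structure on the component $V$ of the boundary of $M_j$. Theorem \ref{bounded} gives
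$$d_{k-1}\le D_0,\qquad d_j\le k_0\,d_{j+1}\quad(j<k).$$
Thus $\rho_n|\G_j$ and $\rho'_n|\G_j$ are conjugate by a quasi-conformal homeomorphism with dilatation at most $\exp(2D_0k_0^{k-1-j})$.

Letting $n\to\infty$, we see that $\vartheta|\G_j$ is induced by a quasi-conformal homeomorphism satisfying the same bound. Letting $k\to\infty$, we see that it is induced by a M\"obius transformation. Since $\G_1$ is non-elementary, this transformation does not depend on $j$. So it induces $\vartheta$, and gives an isometry homotopic to $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Mostow}]
Let $f:N\to N'$ be a homeomorphism, inducing $\vartheta$. We orient $N'$ so that $f$ preserves orientation. Since $N$ has no tame ends, all the ends of all the $N_k$ are transient. Suppose that $\vartheta(g)$ is parabolic for some $g\in\G_j$. Then, for every $k\geq j$, the loop $g$ can be homotoped out of every compact subset of $N_k$. So $g$ is conjugate in $\G_k$ into a boundary component of $M_k$. As $g$ is loxodromic, this contradicts Lemma \ref{separation}. Hence $N'$ has no cusps, and Theorem \ref{main} applies.
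\end{proof}

\section{Appendix}
We prove Proposition \ref{continuity}, beginning with a standard argument on univalent functions.

\begin{lem}\label{univalent}
Let $\rho_n\to\rho$ be an algebraically convergent sequence of discrete faithful representations of a non-abelian group. Let $X$ be a hyperbolic Riemann surface of finite type, possibly disconnected. Suppose that an exhausting sequence of subsurfaces of $X$ embeds into the conformal boundaries of the $\rho_n$, with dilatations tending to $1$. Suppose that the embeddings induce fixed injective homomorphisms on the fundamental groups of the components. Then $X$, with these markings, is a union of components of the conformal boundary of $\rho$.
\end{lem}
\begin{proof}
For each component of $X$, lift the embeddings to equivariant embeddings of subsets exhausting its universal cover. They omit the limit sets, and hence three points converging to distinct limits. So they form a normal family. A limit is holomorphic and equivariant under a non-elementary group. It is therefore non-constant, and hence univalent.

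By Hurwitz's theorem, translates of the images which are disjoint for every $n$ remain disjoint in the limit. So $X$ embeds conformally into the conformal boundary of $\rho$. As $X$ has finite type, its image is a union of components with finitely many points removed. No point is actually removed, because the peripheral loops of $X$ are non-trivial in the group.
\end{proof}

\begin{proof}[Proof of Proposition \ref{continuity}]
Let $(M',P')$ be the piece of $Y_\infty$ containing $H$. It lies in a piece of $Y_t$, so we get discrete faithful representations $\rho_t$ of $\pi_1(M')$. Choose a pants decomposition of its free boundary such that adding it to $P'$ gives a pared manifold. This pared manifold is acylindrical, because its free boundary consists of pairs of pants.

The curves of the decomposition and the cores of the annuli of $P'$ have bounded lengths under $\rho_t$, by Bers' inequality. Thurston's relative boundedness theorem \cite[Theorem 3.1]{Th3} says that a length bound on such a system of curves confines the representations to a compact set. So $\rho_t$ converges to some $\rho$ along a sequence $t\to\infty$.

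By Lemma \ref{univalent}, the conformal boundary of $\rho$ contains the restriction of $Y_\infty$ to the free boundary of $M'$. This surface has Euler characteristic $2\chi(M')$, which is that of the whole free boundary of a relative compact core for $\rho$. So there are no further components. Thus the domains of discontinuity of $\rho$ and of the geometrically finite structure assigned to the piece are equivariantly conformally equivalent. By Marden's isomorphism theorem \cite[Theorem 8.1]{Ma}, the two representations are conjugate.

Finally, apply Lemma \ref{univalent} to $\rho_t|H$ and the limit of $\sigma_V(Y_t)$. It shows that this limit is the bottom of $\rho(H)$, which is $\sigma_V(Y_\infty)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ag} I.\ Agol, Tameness of hyperbolic 3-manifolds, arXiv:math/0405568.
\bibitem{BD} D.\ Barrett and J.\ Diller, Contraction properties of the Poincar\'e series operator, Michigan Math.\ J.\ {\bf 43} (1996).
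\bibitem{Bo} F.\ Bonahon, Bouts des vari\'et\'es hyperboliques de dimension 3, Ann.\ of Math.\ {\bf 124} (1986), 71--158.
\bibitem{BBB} M.\ Bridgeman, J.\ Brock and K.\ Bromberg, The Weil-Petersson gradient flow of renormalized volume and 3-dimensional convex cores, arXiv:2003.00337.
\bibitem{BB} J.\ Brock and K.\ Bromberg, Geometric inflexibility and 3-manifolds that fiber over the circle, J.\ Topol.\ {\bf 4} (2011), 1--38.
\bibitem{BCM} J.\ Brock, R.\ Canary and Y.\ Minsky, The classification of Kleinian surface groups, II: The ending lamination conjecture, Ann.\ of Math.\ {\bf 176} (2012), 1--149.
\bibitem{BMNS} J.\ Brock, Y.\ Minsky, H.\ Namazi and J.\ Souto, Bounded combinatorics and uniform models for hyperbolic 3-manifolds, J.\ Topol.\ {\bf 9} (2016), 451--501.
\bibitem{BKM} K.\ Bromberg, A.\ Kent and Y.\ Minsky, Skinning bounds along thick rays, arXiv:1803.09777.
\bibitem{CG} D.\ Calegari and D.\ Gabai, Shrinkwrapping and the taming of hyperbolic 3-manifolds, J.\ Amer.\ Math.\ Soc.\ {\bf 19} (2006), 385--446.
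\bibitem{Ca} R.\ Canary, A covering theorem for hyperbolic 3-manifolds and its applications, Topology {\bf 35} (1996), 751--778.
\bibitem{CM} R.\ Canary and D.\ McCullough, Homotopy equivalences of 3-manifolds and deformation theory of Kleinian groups, Mem.\ Amer.\ Math.\ Soc.\ {\bf 172} (2004), no.\ 812.
\bibitem{Cr} T.\ Cremaschi, Hyperbolization of infinite-type 3-manifolds, preprint (2019).
\bibitem{JS} W.\ Jaco and P.\ Shalen, Seifert fibered spaces in 3-manifolds, Mem.\ Amer.\ Math.\ Soc.\ {\bf 21} (1979), no.\ 220.
\bibitem{Jo} K.\ Johannson, Homotopy equivalences of 3-manifolds with boundaries, Lecture Notes in Math.\ {\bf 761}, Springer, 1979.
\bibitem{Jor} T.\ J{\o}rgensen, On discrete groups of M\"obius transformations, Amer.\ J.\ Math.\ {\bf 98} (1976), 739--749.
\bibitem{Ke} A.\ Kent, Skinning maps, Duke Math.\ J.\ {\bf 151} (2010), 279--336.
\bibitem{KM} A.\ Kent and Y.\ Minsky, Thick-skinned 3-manifolds, Geom.\ Funct.\ Anal.\ {\bf 24} (2014), 1981--2001.
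\bibitem{LZ} Y.\ Luo and Y.\ Zhang, Disk patterns, quasi-duality and the uniform bounded diameter conjecture, arXiv:2408.10344.
\bibitem{Ma} A.\ Marden, The geometry of finitely generated Kleinian groups, Ann.\ of Math.\ {\bf 99} (1974), 383--462.
\bibitem{MM} H.\ Masur and Y.\ Minsky, Geometry of the complex of curves II: Hierarchical structure, Geom.\ Funct.\ Anal.\ {\bf 10} (2000), 902--974.
\bibitem{MaMu} Y.\ Matsushima and S.\ Murakami, On vector bundle valued harmonic forms and automorphic forms on symmetric Riemannian manifolds, Ann.\ of Math.\ {\bf 78} (1963), 365--416.
\bibitem{Mc1} C.\ McMullen, Amenability, Poincar\'e series and quasiconformal maps, Invent.\ Math.\ {\bf 97} (1989), 95--127.
\bibitem{Mc2} \bysame, Iteration on Teichm\"uller space, Invent.\ Math.\ {\bf 99} (1990), 425--454.
\bibitem{Mc3} \bysame, Renormalization and 3-manifolds which fiber over the circle, Ann.\ of Math.\ Studies {\bf 142}, Princeton Univ.\ Press, 1996.
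\bibitem{Mi1} Y.\ Minsky, Bounded geometry for Kleinian groups, Invent.\ Math.\ {\bf 146} (2001), 143--192.
\bibitem{Mi2} \bysame, The classification of Kleinian surface groups, I: Models and bounds, Ann.\ of Math.\ {\bf 171} (2010), 1--107.
\bibitem{Mo} J.\ Morgan, On Thurston's uniformization theorem for three-dimensional manifolds, {\em The Smith conjecture}, Academic Press (1984), 37--125.
\bibitem{NS} H.\ Namazi and J.\ Souto, Non-realizability and ending laminations: Proof of the density conjecture, Acta Math.\ {\bf 209} (2012), 323--395.
\bibitem{OhL} K.\ Ohshika, Ending laminations and boundaries for deformation spaces of Kleinian groups, J.\ London Math.\ Soc.\ {\bf 42} (1990), 111--121.
\bibitem{OhC} \bysame, Constructing geometrically infinite groups on boundaries of deformation spaces, J.\ Math.\ Soc.\ Japan {\bf 61} (2009), 1261--1291.
\bibitem{OhD} \bysame, Realising end invariants by limits of minimally parabolic, geometrically finite groups, Geom.\ Topol.\ {\bf 15} (2011), 827--890.
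\bibitem{OS} K.\ Ohshika and T.\ Soma, Geometry and topology of geometric limits I, {\em In the tradition of Thurston}, Springer (2020).
\bibitem{SS} J.\ Souto and M.\ Stover, A Cantor set with hyperbolic complement, Conform.\ Geom.\ Dyn.\ {\bf 17} (2013), 58--67.
\bibitem{Su} D.\ Sullivan, On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions, Ann.\ of Math.\ Studies {\bf 97} (1981), 465--496.
\bibitem{Th} W.\ Thurston, The geometry and topology of three-manifolds, lecture notes, Princeton University, 1978--1981.
\bibitem{Th3} \bysame, Hyperbolic structures on 3-manifolds, III: Deformations of 3-manifolds with incompressible boundary, arXiv:math/9801058.
\end{thebibliography}
\end{document}
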